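\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\calclayout
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\ra}{\rightarrow}
\newcommand{\cvg}{\mathrm{cvg}}
\newcommand{\irr}{\mathrm{irr}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\title{Gonalities of curves on general complete intersections over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We bound the gonality of every curve on a Zariski general complete intersection over an arbitrary field, finite fields included. We show that on a general hypersurface of large degree $d$ in $\PP^N$ every curve has gonality at least $d-N+1$. The covering gonality therefore satisfies this bound with no separability hypothesis, and the geometric degree of irrationality is $d-1$. We also show that every curve on a general complete intersection of multidegree $(d_1,\ldots,d_r)$ has gonality at least $c(N)d_1\cdots d_r$. The results on hypersurfaces follow from a description of their points of degree $O(d)$ over function fields.
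\end{abstract}
\maketitle

\section{Introduction}
The \emph{gonality} of an integral curve over an algebraically closed field is the least degree of a map from its normalization to $\PP^1$. Two invariants extend it to a variety $X$ of dimension $n$. The \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant map $X\dashrightarrow\PP^n$. The \emph{covering gonality} $\cvg(X)$ is the least $e$ such that $X$ is dominated by a family of curves of gonality $e$. As in \cite{Smi20}, the map from the total space of the family to $X$ may be inseparable.

Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite{BDELU17} proved that a smooth complex hypersurface of degree $d$ in $\PP^N$ has $\cvg(X)\geq d-N+1$, and that $\irr(X)=d-1$ if $X$ is very general and $d\geq 2N-1$. They asked whether the covering gonality of a complete intersection grows like the product of the degrees. Over $\mathbb C$, the covering gonality of very general hypersurfaces was computed in \cite{BCFS19}, and the question was answered by Chen, Church and Zhao \cite{CCZ24}. In positive characteristic, Smith \cite{Smi20} showed that the bound $d-N+1$ survives for separable families. It fails for inseparable ones.

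\begin{example}[\cite{SK79}]
In characteristic $p$, the Fermat surface of degree $d$ is unirational whenever $d$ divides $p^v+1$ for some $v$. Its covering gonality is then $1$.
\end{example}

For arbitrary families, Smith proved that a \emph{very general} complete intersection over an uncountable field satisfies $\cvg(X)\geq\frac12(\sum d_i-N+2)$. This bound is additive and loses a factor of two. Since it excludes countably many subvarieties of the parameter space, it also says nothing over $\overline{\FF}_p$. There we know of no earlier bound beyond $\cvg(X)\geq2$, due to Riedl and Woolf \cite{RW18}. In this article we obtain bounds on a single Zariski open set, and for all curves at once.

\begin{definition}\label{general}
Let $\mathcal S_d$ be the affine space over $\ZZ$ of forms of degree $d$ on $\PP^N$. A property holds for a \emph{general} hypersurface if there is an open set $U\subset\mathcal S_d$, meeting every fiber over $\operatorname{Spec}\ZZ$, such that the property holds at every geometric point of $U$. We use $\prod_i\mathcal S_{d_i}$ in the same way for complete intersections.
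\end{definition}

Such a property holds for a proportion $1-O(1/q)$ of the hypersurfaces of degree $d$ over $\FF_q$, uniformly in the characteristic. Throughout, $N\geq3$ and $k$ is algebraically closed.

\begin{theorem}\label{mainHypersurfaces}
Let $X\subset\PP^N_k$ be a general hypersurface of degree $d\geq d_0(N)$.
\begin{enumerate}
\item Every curve on $X$ has gonality at least $d-N+1$. Every map of degree less than $d$ from the normalization of such a curve onto $\PP^1$ is a projection from a point of $X$.
\item We have $\cvg(X)\geq d-N+1$ and $\irr(X)=d-1$.
\end{enumerate}
\end{theorem}

For surfaces the bound is attained by tangent plane sections. In every dimension it is optimal up to an additive constant, since $\cvg(X)\leq d-1$.

\begin{theorem}\label{mainCompleteIntersections}
Let $X\subset\PP^N_k$ be a general complete intersection of multidegree $d_1\leq\cdots\leq d_r$, with $r<N$.
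\begin{enumerate}
\item Every curve on $X$ has gonality at least $c(N)d_1\cdots d_r$, where $c(N)>0$ depends only on $N$.
\item Suppose each $d_i$ is large in terms of $N,d_1,\ldots,d_{i-1}$. Then every curve on $X$ has degree at least $d_1\cdots d_r$ and gonality at least $d_1\cdots d_r-c$, where $c$ depends only on $N,d_1,\ldots,d_{r-1}$.
\end{enumerate}
The same lower bounds on gonality hold for $\cvg(X)$.
\end{theorem}

Theorem \ref{mainHypersurfaces} will be deduced from a statement over function fields. Let $T$ be a smooth projective curve of genus $g_T$ over $k$, and let $K=k(T)$. A closed point $x$ of $X_K$ determines a smooth projective curve $C$ with function field $K(x)$, together with maps $\pi:C\ra T$ and $\varphi:C\ra X$. We write
\[
e=\deg\pi,\qquad \delta=\deg\varphi^*\OO(1),\qquad g=g(C).
\]
We call $x$ \emph{mobile} if $d\varphi\neq0$. In characteristic zero this means that $\varphi$ is nonconstant. In characteristic $p$ it means that $\varphi$ does not factor through Frobenius.

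\begin{theorem}\label{main}
For every $A\geq1$ there are constants $d_0,c$, depending only on $N$ and $A$, with the following property. Let $X\subset\PP^N_k$ be a general hypersurface of degree $d\geq d_0$. For any $T$, let $x$ be a separable mobile point of $X_K$ with $e\leq Ad$ and $\delta>d(g_T-1)$. Then $x$ lies on an integral curve $\Lambda\subset\PP^N_K$, not contained in $X_K$, such that
\[
d\deg\Lambda-c\leq e\leq d\deg\Lambda .
\]
If $T=\PP^1$, all other points of $X_K\cap\Lambda$ are defined over $k$.
\end{theorem}

This gives a function field analogue, in every dimension, of the theorem of Debarre and Klassen on points of low degree on plane curves \cite{DK94}.

\begin{corollary}\label{points}
Let $X$ be a general hypersurface of degree $d\geq d_0(N)$. Every mobile point of $X_K$ of degree at most $d-2N$ satisfies $\delta\leq d(g_T-1)$. In particular, if $X$ is defined over $\FF_q$, it has only finitely many mobile points of degree at most $d-2N$ over any global function field containing $\FF_q$.
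\end{corollary}

\begin{remark}
We do not make $d_0$ or the open sets explicit. Over $\mathbb C$, bounds for all curves on \emph{very general} hypersurfaces and complete intersections appear in \cite{BDELU17,CCZ24}. For Zariski general complex hypersurfaces, the hyperbolicity theorem of Cadorel, Campana and Rousseau \cite{CCR} gives a bound of order $\sqrt d$; see also \cite{GP24}. The closest precedent for Theorems \ref{mainCompleteIntersections}(2) and \ref{main} is due to Levinson, Stapleton and Ullery \cite{LSU23}. They use a Cayley--Bacharach theorem of Banerjee to show that the fibers of maps computing $\irr(X)$ lie on curves of small degree.
\end{remark}

The argument of \cite{BDELU17} pulls back canonical forms, and these vanish on an inseparable family. We instead treat one curve at a time. A genus bound forces the fibers of $\pi$ onto curves $\Lambda$ of bounded degree. If they fill only part of $X\cap\Lambda$, then $X$ is tangent to the surface swept out by $\Lambda$ far too often. The main work is to bound the number of these tangencies.

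The paper is arranged as follows. Section \ref{basic} contains the properties of general hypersurfaces and of finite sets that we need. In Section \ref{bounds} we state the bound on tangencies, Proposition \ref{tangency}, and deduce the results above. Section \ref{tangencies} proves that proposition.

\section{Basic properties of general hypersurfaces}\label{basic}
The word \emph{bounded} and the symbol $O(\cdot)$ refer to constants depending only on $N$ and on parameters declared to be fixed. They never depend on $d$, $k$ or $T$, and $d$ is assumed large with respect to them. A constructible subset of $\mathcal S_d$ containing the generic point of each fiber contains an open set as in Definition \ref{general}. So we may count dimensions one characteristic at a time. We write $H$ for the hyperplane class. We will use the fact that gonality does not increase on passing to the image of a curve \cite[Proposition A.1]{Poo07}.

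The \emph{height} of a point of $\PP^n(\overline K)$ is $\hgt=\delta/e$. The height of a finite set $\Sigma\subset\overline K$ is that of the point $(1:\Sigma)$, and the height of a polynomial is that of its set of coefficients. For $\Sigma\subset K$, this is the degree of the least effective divisor bounding the poles of $\Sigma$. The height of a curve $\Lambda\subset\PP^N_{\overline K}$ is that of its Chow form. If $\Lambda$ is defined over $K$ and has closure $S\subset T\times\PP^N$, then $\hgt(\Lambda)=H^2\cdot S$. Intersecting nef divisors on $T\times\PP^n$, after a finite extension of $K$, gives two standard B\'ezout inequalities.
\begin{enumerate}
\item[(B1)] If a hypersurface of degree $a$ defined over $k$ contains no component of $\Lambda$, then the heights of its geometric points of intersection with $\Lambda$ sum to at most $a\hgt(\Lambda)$.
\item[(B2)] Consider forms of bounded degree in boundedly many variables, whose coefficients together have height $\eta$. Every component of dimension at most one of their zero locus has height $O(\eta)$.
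\end{enumerate}

\begin{proposition}\label{properties}
Fix $D$. There is a bounded $\mu$ such that a general hypersurface $X=V(F)$ of degree $d$ is smooth and has the following properties.
\begin{enumerate}
\item $X$ contains no curve of degree at most $D$, and meets every $1$-cycle of degree at most $D$ with multiplicity at most $\mu$ at each point.
\item Let $\Sigma$ be a curve of degree at most $D$ in the flag variety of pairs $(\xi,\ell)$, where $\ell$ is a line through $\xi$. There are at most $\mu$ points $\xi\in X$ such that $(\xi,\ell)\in\Sigma$ for some $\ell$ tangent to $X$ at $\xi$.
\item If $\Lambda\subset\PP^N_{\overline K}$ is a curve of degree at most $D$, then every $\xi\in X\cap\Lambda$ has $\hgt(\xi)\leq\mu\hgt(\Lambda)$.
\item At each point of $X$, only finitely many lines have contact of order at least $N$. Only finitely many lines meet $X$ with total multiplicity at least $2N$ at one or two points.
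\end{enumerate}
\end{proposition}
\begin{proof}
For (1), take a branch of an integral curve of degree at most $D$. Some linear form vanishes on it to order between $1$ and $D$. The powers of this form show that vanishing to order $Dn$ on the branch imposes at least $n$ conditions on $F$, for $n\leq d$. Pointed curves of degree at most $D$ depend on boundedly many parameters, so (1) follows.

For (2), a choice of $\Sigma$ and of $n$ points on it with distinct $\xi$ depends on $n+O(1)$ parameters. It imposes $2n$ conditions on $F$ when $d\geq2n-1$.

For (3), let $\mathrm{Ch}$ be the projective variety of Chow forms of $1$-cycles of a given degree at most $D$, with hyperplane class $H'$. Let $\mathcal I_F\subset\mathrm{Ch}\times\PP^N$ be the set of pairs $(\Lambda,\xi)$ with $\xi\in\Lambda\cap V(F)$. By (1) there is a bounded $a$ such that, in each characteristic, some forms of degrees $a$ and $a+1$ vanish on no curve of degree at most $D$. Let $F$ be a product of powers of these two forms. Then $\mathcal I_F$ is finite over $\mathrm{Ch}$, and $(a+1)H'-H$ is nef on it by (B1). So $(a+2)H'-H$ is ample on $\mathcal I_F$. Ampleness is open in proper families, so the same holds for general $F$. This gives (3).

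For (4) we use the count of \cite{Puk98}. Expand $F=F_0+F_1+\cdots$ at a point. If infinitely many lines have contact at least $N$ there, then $F_0=0$, and some $F_i$ with $1\leq i<N$ vanishes on an $(N-i)$-dimensional component of $V(F_1,\ldots,F_{i-1})\subset\PP^{N-1}$. This is at least $1+\binom Ni>N$ conditions. Finally, lines with two marked points depend on $2N$ parameters, and a divisor of degree $2N$ on a line imposes $2N$ conditions.
\end{proof}

The next proof adapts the method of Brotbek \cite{Bro17}, Brotbek--Darondeau \cite{BD18} and Xie \cite{Xie18}, which is to verify a positivity statement on a hypersurface of Fermat type. We use punctual Hilbert schemes in place of Wronskians, so that the characteristic plays no role. For jet differentials over arbitrary fields see also \cite{Cad26}.

\begin{proposition}\label{genus}
There is a constant $0<\varepsilon\leq1$ depending only on $N$ such that, for a general hypersurface $X$ of large degree $d$, every map $\varphi:C\ra X$ with $d\varphi\neq0$ satisfies $g-1\geq\varepsilon d\delta$.
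\end{proposition}
\begin{proof}
Let $\mathcal H\subset\PP^N\times\mathrm{Hilb}^N(\PP^N)$ parametrize pairs $(x,Z)$, where $Z$ has length $N$ and is supported at $x$. Let $\mathcal H_F$ be the locus where $Z\subset V(F)$. Write $\lambda_j$ for the determinant of the tautological bundle with fibers $H^0(\OO_Z(j))$. Then $\lambda_j\equiv\lambda_0+jNH$ numerically, and $\lambda_N$ is ample. We claim that in each characteristic there is an $F$ such that $\lambda_0-\varepsilon_1dH$ is nef on $\mathcal H_F$, where $\varepsilon_1>0$ depends only on $N$.

Granting this, $2\lambda_0-(\varepsilon_1d-N^2)H$ is ample on $\mathcal H_F$ for this $F$, hence for general $F$. Given $\varphi$, the image in $C\times X$ of the $(N-1)$st infinitesimal neighborhood of the diagonal of $C\times C$ defines a map $C\ra\mathcal H_F$. The tautological bundle $\OO_Z$ embeds in the rank $N$ bundle of principal parts of $C$. So $\deg\lambda_0\leq\binom N2(2g-2)$, and the proposition follows.

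To prove the claim, fix $b$ at least the dimension of every fiber of $\mathcal H$ over $\ZZ$. Write $d=a+br$ with $N\leq a<N+b$, and put
\[
F=\sum_{|I|=b}a_I(X)X^{rI},\qquad\deg a_I=a.
\]
Given $(x,Z)$, let $J=\{i:x_i\neq0\}$, and use affine coordinates $u_i$ normalized by one of the $X_i$ with $i\in J$. On $Z$ we have $u_i^r=0$ for $i\notin J$. For $i\in J$ we have $u_i^r=x_i^r\theta(u_i/x_i)$, where $\theta(z)=\sum_{j<N}\binom rj(z-1)^j$. So if $Z\subset V(F)$, then $w=(x_i^r)_{i\in J}$ solves
\begin{equation}\label{system}
\sum_{\operatorname{supp}I\subset J}a_I(u)\prod_{i\in J}\theta(u_i/x_i)^{I_i}\,w^I=0\quad\text{in }H^0(\OO_Z).
\end{equation}
This is a system of $N$ forms of degree $b$ on $\PP^{|J|-1}$. For fixed $(x,Z)$, every such system arises from some choice of the $a_I$, because $a\geq N$ and the $\theta(u_i/x_i)$ are units. If a system has infinitely many solutions, one of its forms vanishes on a positive dimensional component of the zero locus of the preceding forms. This is at least $b+1$ conditions. We can therefore choose the $a_I$ so that (\ref{system}) has finitely many solutions for every geometric point $(x,Z)$.

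Now take a curve in $\mathcal H_F$ and work over its function field. The coefficients in (\ref{system}) are polynomials in $u$ of degree at most $s=a+bN$ and of height $O(\deg H)$. Expand the monomials of degree at most $s$ in a monomial basis of $H^0(\OO_Z)$. The entries are ratios of Pl\"ucker coordinates, and have height at most $\deg\lambda_s$. By (B2),
\[
r\deg H=\hgt(w)=O(\deg H+\deg\lambda_s).
\]
Since $s$ is bounded and $r\geq d/2b$, the claim follows.
\end{proof}

Let $x$ be a separable closed point of $\PP^N_K$, and let $\Gamma\subset\PP^N(\overline K)$ be its set of $e$ geometric points. Suppose $\Gamma$ imposes independent conditions on forms of degree $j$, as it does for $j=e-1$. Then $\pi_*\varphi^*\OO(j)$ is generically generated by global sections, so has nonnegative degree. By Riemann--Roch,
\begin{equation}\label{castelnuovo}
g-1\leq j\delta+e(g_T-1).
\end{equation}
If $x$ is a mobile point of a general hypersurface of degree $d$, Proposition \ref{genus} then gives
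\begin{equation}\label{basicInequality}
(\varepsilon d-j)\delta\leq e(g_T-1).
\end{equation}

Let $\chi(j)$ be the Hilbert function of $\Gamma$. Let $m(j)$ be the dimension, at a point of $\Gamma$, of the base locus of the forms of degree $j$ vanishing on $\Gamma$. The points of $\Gamma$ are conjugate, so the choice of point does not matter. The second part of the next lemma is a variant of Chardin's bound \cite{Cha89}.

\begin{lemma}\label{hilbert}
Put $c_0=1/(2^NN!)$.
\begin{enumerate}
\item If $m(a)=0$, then $\Gamma$ imposes independent conditions in degree $Na$.
\item If $0\leq b\leq a$, then $\chi(a)\geq c_0\left(\frac{a+1}{b+1}\right)^{m(a)}\chi(b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is a case of the theorem of Chardin and Philippon \cite{CP99}: the isolated common zeros of a set of forms of degree $a$ on $\PP^N$ impose independent conditions in every degree at least $N(a-1)$.

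For (2), put $n=m(a)$. Let $V$ be the union of the $n$-dimensional components of the base locus in degree $a$ that meet $\Gamma$. Then $V\supset\Gamma$, and $V$ has Hilbert function $\chi$ in degrees at most $a$. Its homogeneous coordinate ring $R$ is finite and torsion-free over a polynomial ring in $n+1$ linear forms. Let $M$ be the submodule generated by $R_b$, and let $\rho$ be its rank. Then $\chi(a)\geq\rho\binom{a-b+n}{n}$.

Let $z\in\PP^n$ be general, and suppose $f\in R_b$ lies in $\mathfrak m_z^{b+1}M_z$. The $i$th coefficient of the characteristic polynomial of $f$ is a form of degree $ib$ vanishing to order greater than $ib$ at $z$. So $f$ is nilpotent, and $f=0$. Hence $\chi(b)\leq\rho\binom{b+n}{n}$. The two inequalities give (2) when $a\geq2b$. When $a<2b$, use $\chi(a)\geq\chi(b)$.
\end{proof}

\section{Bounding gonalities}\label{bounds}
The multiplicative bound needs only the results of Section \ref{basic} and a dimension count.

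\begin{proof}[Proof of Theorem \ref{mainCompleteIntersections}(1)]
By shrinking $c(N)$ we may assume $d_r$ is large. A map of least degree $e$ from the normalization of a curve on $X$ to $\PP^1$ is separable. It defines a separable mobile point over $k(\PP^1)$, and we use the notation $\Gamma,\chi,m$ for this point. By (\ref{basicInequality}) and Lemma \ref{hilbert}(1), we have $m(a)\geq1$ whenever $Na\leq\varepsilon d_r$.

We claim that for general $X$ and $a\leq d_i$,
\begin{equation}\label{count}
m(a)\leq r-i\quad\Longrightarrow\quad\chi(d_i)\leq N\chi(a).
\end{equation}
Put $n_0=\chi(a)$ and $n_1=\chi(d_i)$. Choose $n_0$ points of $\Gamma$ that are independent in degree $a$, and extend them to $n_1$ points independent in degree $d_i$. The first $n_0$ points determine the base locus in degree $a$, and the rest lie on its components of dimension at most $r-i$. Such tuples form a constructible set of dimension at most $Nn_0+(r-i)n_1$. Each tuple imposes $n_1$ conditions on each of the last $r-i+1$ equations of $X$. So a general $X$ contains no such tuple unless $n_1\leq Nn_0$. There are finitely many possibilities for $(i,a,n_0,n_1)$, which proves (\ref{count}).

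Let $\eta>0$ be small in terms of $N$, and put $a_i=\lfloor\eta d_i\rfloor$ and $a_0=0$. If $a_i\geq1$, then Lemma \ref{hilbert}(2) gives
\[
\chi(d_i)\geq\chi(\lfloor\varepsilon d_i/N\rfloor)\geq\frac{c_0\varepsilon}{2N\eta}\chi(a_i)>N\chi(a_i).
\]
So $m(a_i)\geq r-i+1$ by (\ref{count}). This also holds if $a_i=0$, since $m(0)=N$. Applying Lemma \ref{hilbert}(2) repeatedly,
\[
e\geq\chi(a_r)\geq c_0^r\prod_{i=1}^r\left(\frac{a_i+1}{a_{i-1}+1}\right)^{r-i+1}=c_0^r\prod_{i=1}^r(a_i+1)\geq(c_0\eta)^rd_1\cdots d_r.\qedhere
\]
\end{proof}

The sharp bounds require the following estimate, which we prove in Section \ref{tangencies}. It improves the constant $\varepsilon$ of Proposition \ref{genus} to nearly the optimal value $1/2$ for the curves that concern us.

\begin{proposition}\label{tangency}
Fix $D_0$, and let $X$ be a general hypersurface of large degree $d$. Let $\Lambda\subset\PP^N_K$ be an integral, geometrically reduced curve of degree at most $D_0$ and height $h\geq g_T$. Let $x$ be a mobile point of $X_K$ at which $\Lambda$ is smooth and meets $X_K$ transversely. Then
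\[
(d-3)\delta-(2g-2)\leq O(d^{3/2}h).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
We first construct $\Lambda$. The hypotheses give $e(g_T-1)\leq A\delta$. By (\ref{basicInequality}), $\Gamma$ is not independent in any degree less than $\varepsilon d-A$. Hence $e\geq\varepsilon d/2$, and $m(a)\geq1$ for $a=\lfloor\varepsilon d/2N\rfloor$. For $s\leq a$, two applications of Lemma \ref{hilbert}(2) give
\[
Ad\geq\chi(a)\geq c_0\frac{a+1}{s+1}\chi(s)\geq c_0^2(a+1)(s+1)^{m(s)-1}.
\]
So $m(s)=1$ for some bounded $s$. Let $\Lambda$ be the union of the components of the base locus in degree $s$ that meet $\Gamma$. It is a reduced curve over $\overline K$ of bounded degree $D$.

The curve $\Lambda$ has boundedly many singular points. By Proposition \ref{properties}(1) and (2), it meets $X$ properly and has boundedly many tangencies with $X$. As $\Gamma$ is one large Galois orbit, $\Lambda$ is smooth and transverse to $X$ along $\Gamma$. Its components are therefore conjugate, and each contains at least $e/D$ points of $\Gamma$. By B\'ezout's theorem, $\Lambda$ and $\Gamma$ lie on the same forms of degree $D$. These forms are defined over $K$ and cut out $\Lambda$, scheme-theoretically at its smooth points. So $\Lambda$ descends to an integral, geometrically reduced curve over $K$. Put $h=\hgt(\Lambda)$. By (B1) we have $0<\delta\leq dh$, so $h\geq\max(1,g_T)$.

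Next we bound $g$ from above. A general projection maps the closure of $\Lambda$ in $T\times\PP^N$ finitely onto a surface $S'\subset T\times\PP^2$, and is an isomorphism near $x$. If $f$ denotes the class of a fiber over $T$, then $S'\equiv DH+hf$. Let $\widetilde S$ be the minimal resolution of the normalization of $S'$. Then $K_{\widetilde S}$ is the pullback of $\omega_{S'}$ minus an effective divisor lying over the singular locus of $S'$. The image $C'$ of $C$ in $\widetilde S$ is not in this divisor, so
\[
K_{\widetilde S}\cdot C'\leq(D-3)\delta+e(h+2g_T-2)\leq O(dh).
\]
The class $C'-(e/D)H$ is orthogonal to $f$, so has nonpositive square by the Hodge index theorem. Writing $e=\vartheta dD$ with $0<\vartheta\leq1$, adjunction gives
\[
2g-2\leq2\vartheta d\delta-\vartheta^2d^2h+O(dh).
\]
Together with Proposition \ref{tangency}, this yields
\[
(1-2\vartheta)d\delta+\vartheta^2d^2h\leq O(d^{3/2}h).
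\]
The left side is linear in $\delta\in[0,dh]$, so is at least $\min(\vartheta,1-\vartheta)^2d^2h$. Since $\vartheta\geq\varepsilon/2D$, we conclude that $dD-e=O(d^{3/4})$.

It remains to study the \emph{residual} points, meaning the geometric points of $X\cap\Lambda$ outside $\Gamma$. Each has degree $O(d^{3/4})$ over $K$. If a residual point $\xi$ is mobile, then (\ref{basicInequality}) gives
\begin{equation}\label{residual}
0<\hgt(\xi)\leq\frac{2(g_T-1)}{\varepsilon d}.
\end{equation}
Here, if $\xi$ is inseparable, we first replace $K$ by its purely inseparable closure in $K(\xi)$, which has the same genus and over which $\xi$ is separable. If $\xi$ is not mobile, it is rational over the separably closed field $K_0$, where $K_0=k$ in characteristic zero and $K_0=(K^{\mathrm{sep}})^p$ in characteristic $p$.

Suppose that a geometric component $\Lambda_1$ of $\Lambda$ contains $D^2+1$ residual points of the same kind. The forms of degree $D$ through these points cut out $\Lambda_1$, scheme-theoretically at its smooth points. If the points are not mobile, these forms are defined over $K_0$. The transverse intersections of $\Lambda_1$ with $X$ are then rational over $K_0$, contradicting the mobility of $x$. If the points are mobile, then (\ref{residual}), Cramer's rule and (B2) give $h=O(g_T/d)$, contradicting $h\geq\max(1,g_T)$. So there are at most $2D^3$ residual points. Their multiplicities are bounded by Proposition \ref{properties}(1), and hence $dD-e$ is bounded.

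Finally let $T=\PP^1$. A nonconstant residual point would give a curve on $X$ of bounded gonality, which (\ref{basicInequality}) forbids.
\end{proof}

\begin{proof}[Proof of Corollary \ref{points}]
As above, we may assume $x$ is separable. Suppose $\delta>d(g_T-1)$. Since $e\leq d$, the curve $\Lambda$ is a line, and it is not defined over $k$. The preceding proof shows that there is at most one residual point of each kind. Proposition \ref{properties}(4) then gives $d-e<2N$, a contradiction. The last assertion follows from Northcott's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainHypersurfaces}]
Let $C$ be the normalization of a curve on $X$, and let $\pi:C\ra\PP^1$ be separable of degree $e<d$. By Theorem \ref{main}, the generic fiber lies on a line $\Lambda$ whose other intersections with $X$ are defined over $k$. The line itself is not defined over $k$, so there is just one such point $\xi$, with multiplicity $d-e$. Thus $\pi$ is the projection from $\xi$, and $d-e\leq N-1$ by Proposition \ref{properties}(4). An inseparable map of degree less than $d$ would yield a separable one of degree less than $d/2$, which we have just excluded. This proves (1), and with it the bound on $\cvg(X)$.

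Projection from a point gives $\irr(X)\leq d-1$. Let $\psi:X\dashrightarrow\PP^{N-1}$ be dominant of degree $e<d$, and restrict it to an open set over which it is finite and flat. Each component of the preimage of a general line maps to that line with degree at least $d-N+1>e/2$. So the preimage is irreducible and generically reduced, and (1) applies to it. The fiber over a general point $z$ therefore spans a line meeting $X$ in a single further point $\xi(z)$, and $\xi$ is constant along general lines of $\PP^{N-1}$. Hence $\xi$ is constant. A general line through this smooth point meets $X$ there transversely, so $e=d-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainCompleteIntersections}(2)]
We use induction on $r$. Let $X'$ be cut out by the first $r-1$ equations, and put $D=d_1\cdots d_{r-1}$. Every curve on $X'$ has degree at least $D$. Given a curve on $X$ with a separable pencil of degree $e\leq Dd_r$, apply Theorem \ref{main} to the last hypersurface, with $A=D$. By B\'ezout's theorem $\Lambda\subset X'_K$. So $\deg\Lambda\geq D$ and $e\geq Dd_r-c$.

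Now suppose a curve on $X$ has degree $\delta<Dd_r$. Enlarge $k$, and take a pencil of hyperplanes that is generic over the original field $k_1$. Let $H_t$ be its generic member. By B\'ezout's theorem, $\Lambda$ lies in $H_t$ and is determined by the section of our curve by $H_t$. So the residual points are algebraic over $k_1(H_t)$. They are also constant, so they lie on the axis of the pencil. But the axis is a generic hyperplane of $H_t$ over $k_1(H_t)$. Hence there are no residual points, and $\delta=d_r\deg\Lambda\geq Dd_r$, a contradiction.
\end{proof}

\section{Tangencies over function fields}\label{tangencies}
In this section we prove Proposition \ref{tangency}. We construct an auxiliary polynomial that vanishes at the tangencies, and differentiate it along deformations of $X$ that preserve them. Differentiating in the direction of the equation is modeled on Siu's use of slanted vector fields \cite{Siu15}. The counting argument is the usual one of Diophantine approximation.

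Let $X=V(F)$ satisfy Proposition \ref{properties} for a sufficiently large bounded $D$, and let $T,\Lambda,x$ be as in Proposition \ref{tangency}. Note that $x$ is separable, $h\geq1$, $e=O(d)$ and $\delta\leq dh$.

Let $\mathcal L_1,\mathcal L_2\subset\varphi^*T_{\PP^N}$ be the line subbundles generically tangent to $\Lambda$ and to $C$. They are distinct, since only $\mathcal L_2$ is tangent to $X$. Let $\Pi$ be the rank two subbundle that they generically span. Define $E$ to be the zero divisor of
\[
dF:\Pi/\mathcal L_2\ra\varphi^*\OO(d).
\]
The Euler sequence gives $\deg\Pi\leq3\delta$, and $\deg\mathcal L_2\geq2-2g$. So $\deg E\geq(d-3)\delta-(2g-2)$, and it suffices to prove that $\deg E=O(d^{3/2}h)$.

\begin{lemma}\label{fibers}
If $z\in K^\times$ is regular along $\pi(E)$, then $\sum_{w\in\operatorname{Supp}E}\ord_w(z)=O(\hgt(z))$.
\end{lemma}
\begin{proof}
It is enough to bound the sum of the ramification indices of $\pi$ at the points $w\in\operatorname{Supp}E$ over a given $t\in T$. The pairs $(\varphi(w),\mathcal L_{1,w})$ lie on the specialization at $t$ of the curve of pointed tangent lines to $\Lambda$, which has bounded degree. Each $\mathcal L_{1,w}$ is tangent to $X$. So there are boundedly many points $\varphi(w)$, by Proposition \ref{properties}(2). The ramification indices over one such point sum to at most the intersection multiplicity of $X$ with the specialization of $\Lambda$ there. This is bounded by Proposition \ref{properties}(1).
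\end{proof}

We now choose equations and coordinates. Put $s=D_0+1$. The cones over $\Lambda$ with vertex defined over $k$ have equations whose coefficients are $k$-linear in the Chow form. They cut out $\Lambda$, scheme-theoretically at smooth points. Multiply them by monomials to reach degree $s$; the resulting linear system embeds $\PP^N\setminus\Lambda$. By Bertini's theorem, $N-1$ general $k$-linear combinations $Q_1,\ldots,Q_{N-1}$ define a geometrically reduced curve $\Lambda^+$ that contains $\Lambda$ and agrees with it near $x$. By (B2), $\hgt(\Lambda^+)=O(h)$.

Write the finite scheme $Z=\Lambda^+\cap X_K$ as $Z_0\sqcup Z_1$, where $Z_1\ni x$ is the \'etale part. By Proposition \ref{properties}, $Z_0$ has bounded length and every point of $Z$ has height $O(h)$. Make a general linear change of coordinates over $k$, and put $u_i=X_i/X_0$. We then have the following.
\begin{itemize}
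\item The hyperplane $X_0=0$ misses $Z$ and $\varphi(E)$, and $\Lambda^+$ misses $X_0=X_1=0$.
\item The function $u_1$ is a local coordinate on $\Lambda$ at $x$, is nonzero at $x$, and separates $x$ from $Z_0$.
\item After scaling so that $Q_i(0)=1$, each $Q_i$ is regular along $\pi(E)$ and has height at most $h$.
\end{itemize}

Fix a point $\infty\in T\setminus\pi(E)$. By Riemann--Roch, a finite subset of $K$ of height $\eta$ can be scaled by an element of $K^\times$ so as to have poles only at $\infty$, of order at most $\eta+g_T$. There is also a nonzero vector field $\partial$ on $T$ with a pole only at $\infty$, of order at most $3g_T$. Let $Q_i'$ be obtained by applying $\partial$ to the coefficients of $Q_i$, and let $y$ be the list of coefficients of all the $Q_i$ and $Q_i'$. Then $y$ is regular along $\pi(E)$ and has height $O(h)$. We have $dQ_i(\partial x)=-Q_i'(x)$, and $\partial x$ is not tangent to $\Lambda$. So after reordering, $Q_1'(x)\neq0$.

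Put $\rho=\det(\partial Q_i/\partial u_l)_{i\leq N-1,\,l\geq2}$. Cramer's rule gives polynomial vector fields $v_1,v_2$ with
\[
v_1(u_1)=\rho,\quad v_1(Q_i)=0,\qquad v_2(u_1)=0,\quad v_2(Q_i)=\rho Q_i'.
\]
Set $f_1=v_1(F)$, $f_2=v_2(F)$ and $\gamma=\rho Q_1'$. These are universal polynomials over $\ZZ$ in $(y,F,u)$, of bounded degree in $y$. The first two are linear in $F$ and have degree at most $d+O(1)$ in $u$, and $\gamma$ has bounded degree in $u$. At $x$, the vectors $v_1$ and $v_2+\rho\,\partial x$ are tangent to $\Lambda$. So $v_1$ and $v_2$ are sections of $\Pi$, regular along $E$. Therefore $f_1(x)$ and $f_2(x)$ vanish on the divisor $E$. Also $f_1(x)\neq0$ and $\gamma(x)\neq0$. Finally,
\begin{equation}\label{flow}
F\mapsto F+Q_1G\quad\text{sends}\quad(f_1,f_2)\mapsto(f_1,f_2+\gamma G)
\end{equation}
on the locus $Q_1=0$. If $G$ is constant in $u$, this holds identically.

The next lemma supplies the deformations of $F$.

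\begin{lemma}\label{spanning}
There is an integer $0\leq j\leq d-s$, depending only on $N,D_0,d$, and a polynomial $\sigma\in K[u]$ of bounded degree and height $O(h)$, regular along $\pi(E)$ and nonzero at $x$, with the following property. The space $K[u]_{\leq j}$ is spanned over $K$ by polynomials $G$ such that
\begin{enumerate}
\item the coefficients of $G$ have poles only at $\infty$, of order $O(dh)$, and
\item $\sigma(x)G(x)$ vanishes on $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a bounded $s_1\geq Ns$ exceeding the bound on the length of $Z_0$. Let $\sigma\in K[u_1]$ be the characteristic polynomial of $u_1$ on $Z_0$, multiplied by a power of $u_1$ to have degree $s_1$, and scaled to have poles only at $\infty$. Put $n=d+(N-1)s$ and $j=n-s_1$.

We first interpolate on $Z$. Write $(g_1,\ldots,g_N)=(Q_1,\ldots,Q_{N-1},F)$ and $g_i(u)-g_i(u')=\sum_lg_{il}(u,u')(u_l-u_l')$, using the usual divided differences. The B\'ezoutian $\Delta=\det(g_{il})$ has degree at most $n$ and height $O(h)$, and is regular along $\pi(E)$. We have $\Delta(u,u)=\pm f_1$. For a geometric point $\xi$ of $Z$, each $(u_l-\xi_l)\Delta(u,\xi)$ lies in the ideal of $Z$. So $\Delta(u,\xi)$ vanishes on the scheme $Z\setminus\xi$.

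Let $\xi$ be a closed point of $Z_1$, with associated curve $C_\xi$ and invariants $e_\xi,\delta_\xi,g_\xi$. We have $\delta_\xi=O(e_\xi h)$ and $e_\xi=O(d)$. So (\ref{castelnuovo}) gives $g_\xi=O(e_\xi dh)$. Let $H_\infty$ be the divisor $X_0=0$ on $C_\xi$. For a suitable $b=O(dh)$, the divisor $(b-1)\pi^*\infty-nH_\infty$ has degree greater than $2g_\xi-2$. Then $H^0(C_\xi,b\pi^*\infty-nH_\infty)$ surjects onto the fiber over $\infty$, so spans $K(\xi)$ over $K$. For $a$ in this space put
\[
W=\operatorname{Tr}_{K(\xi)/K}\big(a\,\Delta(u,\xi)\big)\in K[u]_{\leq n}.
\]
This polynomial has height $O(dh)$. It vanishes on $Z\setminus\xi$ and takes the value $\pm af_1(\xi)$ at $\xi$. In particular $W(x)$ vanishes on $E$, whether or not $\xi=x$.

Let $\mathcal W$ consist of all these polynomials $W$, together with the monomial multiples of the $g_i$ of degree at most $n$. Since $Z$ has no points at infinity, the leading forms of the $g_i$ are a regular sequence. So these multiples span the part of the ideal of $Z$ of degree at most $n$. Thus $\mathcal W$ spans the polynomials of degree at most $n$ that vanish on $Z_0$.

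We next divide by $\sigma$. The leading forms of $Q_1,\ldots,Q_{N-1},\sigma$ have no common zero, so they generate all forms of some bounded degree $s_0$. Choose monomials of degree less than $s_0$ forming a basis of $K[u]/(Q_1,\ldots,Q_{N-1},\sigma)$. By Cramer's rule, each monomial of degree at most $s_0$ is a combination of this basis and of multiples of the $Q_i$ and $\sigma$ of degree at most $s_0$, with coefficients of height $O(h)$. Iterating these finitely many relations at most $n$ times, we obtain a decomposition
\[
W=\sum_iU_i(W)Q_i+V(W)\sigma+R(W)\qquad(W\in K[u]_{\leq n}).
\]
Here $V$ and $R$ are $K$-linear maps whose matrices have height $O(dh)$, we have $\deg V(W)\leq j$, and $R(W)$ lies in the span of the chosen basis.

The map $R$ has bounded rank. By Cramer's rule again, its kernel on the span of $\mathcal W$ is spanned by sums $W=\sum c_iW_i$ with boundedly many terms, where $W_i\in\mathcal W$ and $\hgt(c_i)=O(dh)$. Scale such a sum so that the $c_i$ and $G=V(W)$ have poles only at $\infty$, of order $O(dh)$. Then $\sigma(x)G(x)=\sum c_iW_i(x)$ vanishes on $E$, so $G$ satisfies (1) and (2).

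Finally let $G_0\in K[u]_{\leq j}$ be arbitrary. Then $\sigma G_0$ lies in the span of $\mathcal W$ and in the kernel of $R$. As $\sigma$ is a nonzerodivisor modulo the $Q_i$, the difference $G_0-V(\sigma G_0)$ lies in their ideal. It is therefore a combination of monomial multiples of the $Q_i$ of degree at most $j$. After scaling, these also satisfy (1) and (2).
\end{proof}

We now construct the auxiliary polynomial. Let $k_0$ be $\ZZ$ or $\FF_p$. Let $Y$ be the affine space over $k_0$ of all lists $y=(Q_i,Q_i')_i$ of polynomials of degree at most $s$ with $Q_i(0)=1$. Its dimension is bounded. We regard $\mathcal S=\mathcal S_d\otimes k_0$ as the space of polynomials in $u$ of degree at most $d$.

\begin{lemma}\label{auxiliary}
There is an integer $\beta=O(\sqrt d)$ with the following property. For every integral closed subscheme $\BB\subset Y\times\mathcal S$ dominating $\mathcal S$, there are an integer $\kappa\geq1$ and polynomials $P(y,F)$, $A_1(y,F,u)$, $A_2(y,F,u)$ over $k_0$ such that:
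\begin{enumerate}
\item $P$ has degree at most $\kappa\beta d$ in $y$;
\item for $(y,F)$ in a dense open subset of $\BB$, the polynomial $G\mapsto P(y,F+Q_1G)$, where $\deg G\leq j$, vanishes to order at most $2\kappa\beta$ at $G=0$;
\item we have $\gamma^{\kappa\beta}P=A_1f_1^\kappa+A_2f_2^\kappa$ at every field-valued point $(y,F+Q_1G,u)$ such that $(y,F)\in\BB$, $\deg G\leq j$, and $u$ is a common zero of $F$ and the $Q_i$ with $f_1\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each monomial $M$ of degree at most $j$ defines an action $F\mapsto F+\nu Q_1M$ of the additive group on $Y\times\mathcal S$, and these actions commute. Replace $\BB$ by the closure of its orbit under $M_1=1$. Repeat this with any monomial under which the result is not yet invariant. Each repetition raises the dimension of the generic fiber over $\mathcal S$. We thus find boundedly many monomials $M_1,\ldots,M_m$ such that the closure $\BB^+$ of the image of
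\begin{equation}\label{sweep}
\BB\times\Aff^m\ra Y\times\mathcal S,\qquad(y,F,\nu)\mapsto\Big(y,F+Q_1\sum_i\nu_iM_i\Big)
\end{equation}
is invariant under all the actions. We give $\BB^+$ its reduced structure.

Divide the coefficients of $F$ into two groups. Let $\lambda$ denote the coefficients of the monomials $u^\alpha M_i$ with $|\alpha|\leq s$, and let $\theta$ denote the rest. There are boundedly many $\lambda$, and the translations in (\ref{sweep}) do not change $\theta$. Let $\Omega$ be the fraction field of $k_0[\theta]$. The generic fiber $\BB^+_\Omega$ is an integral affine variety of bounded dimension. Let $B\subset\BB^+_\Omega$ be the locus $F(0)=0$. Since $Q_1(0)=1$, the formula $F=F^\circ+\tau Q_1$ identifies $\BB^+_\Omega$ with $B\times\Aff^1$. Put $q=\dim B$; it is positive and bounded.

Let $\mathcal Z\subset\BB^+\times\Aff^N$ be defined by $Q_1=\cdots=Q_{N-1}=F=0$ and $f_1\neq0$. It is \'etale over $\BB^+$, because $\pm f_1$ is the Jacobian determinant. Let $\widetilde B\subset B\times\Aff^N$ be the closure of its restriction to $B$. Then $\mathcal Z_\Omega$ is open in $\widetilde B\times\Aff^1$. By (\ref{flow}), $f_1$ is independent of $\tau$ and $f_2=f_2^\circ+\tau\gamma$.

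Give the variables $y$ and $u$ weight $1$, and the variables $\lambda$ weight $d$. Let $\chi_B(n)$ and $\chi_{\widetilde B}(n)$ be the dimensions of the spaces of functions on $B$ and $\widetilde B$ induced by polynomials of weight at most $n$. Then
\[
\chi_B(n)=bn^q+o(n^q),\qquad\chi_{\widetilde B}(n)=\tilde bn^q+o(n^q)
\]
with $b>0$. The reduced scheme $\widetilde B$ is a union of $q$-dimensional components of the intersection of $B\times\Aff^N$ with $N-1$ hypersurfaces of bounded weight and one of weight at most $2d$. B\'ezout's inequality for weighted degrees gives $\tilde b=O(d)\,b$.

We look for $P$ in the form $\sum_{i=0}^{\kappa\beta}P_i\tau^i$, where the $P_i$ are functions on $B$ of weight at most $\kappa\beta d$. As $\kappa\ra\infty$, the dimension of the space of such $P$ is
\begin{equation}\label{unknowns}
(1+o(1))\,b\,\kappa^{q+1}d^q\beta^{q+1}.
\end{equation}
On $\widetilde B\times\Aff^1$ we have
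\[
\gamma^{\kappa\beta}P=\sum_iP_i\,\gamma^{\kappa\beta-i}(f_2-f_2^\circ)^i=\sum_lR_l\,f_2^l,
\]
where the functions $R_l$ on $\widetilde B$, obtained by binomial expansion, depend linearly on $P$. The weights of $f_1$, $f_2^\circ$ and $\gamma$ are at most $3d$, so $R_l$ has weight at most $4\kappa\beta d$. We require that $R_l$ be divisible by $f_1^\kappa$ for each $l<\kappa$. Since $f_1$ is a nonzerodivisor on $\widetilde B$, the number of linear conditions is at most
\[
\kappa\big(\chi_{\widetilde B}(4\kappa\beta d)-\chi_{\widetilde B}(4\kappa\beta d-3\kappa d)\big)\leq3q\,4^{q-1}\,\tilde b\,\kappa^{q+1}d^q\beta^{q-1}+o(\kappa^{q+1}).
\]
Choose $\beta=O(\sqrt d)$ so that $\beta^2>3q\,4^{q-1}\tilde b/b$; this choice can be made independently of $\BB$. For large $\kappa$ there are fewer conditions than (\ref{unknowns}). We obtain a nonzero function $P$ on $\BB^+_\Omega$ with $\gamma^{\kappa\beta}P\in(f_1^\kappa,f_2^\kappa)$ on $\mathcal Z_\Omega$.

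Lift the $P_i$ to polynomials of weight at most $\kappa\beta d$, substitute $\tau=F(0)$ and $F^\circ=F-F(0)Q_1$, and clear denominators in $\theta$. Then $P$ has degree at most $\kappa\beta d$ in $y$ and at most $2\kappa\beta$ in $\lambda$. The ring of $\mathcal Z$ is torsion-free over $k_0[\theta]$, so the identity in (3) holds on all of $\mathcal Z$. The points listed in (3) lie on $\mathcal Z$, by the invariance of $\BB^+$. Finally, the pullback of $P$ under (\ref{sweep}) is nonzero and has degree at most $2\kappa\beta$ in $\nu$. This gives (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{tangency}]
Let $c$ be a large constant, to be chosen independently of $d$. Among the forms satisfying Proposition \ref{properties}, call $F$ \emph{bad} if it admits data $T,\Lambda,x$ with $\deg E>cd^{3/2}h$. We must show that the closure of the bad locus in $\mathcal S_d$ contains no fiber over $\operatorname{Spec}\ZZ$. If it did, the bad locus would be dense in $\mathcal S=\mathcal S_d\otimes k_0$ for $k_0=\ZZ$ or for some $k_0=\FF_p$. Assume that this is the case.

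Each bad example, written in general coordinates, gives a $K$-point $(y,F)$ of $Y\times\mathcal S$. A form lies in the closure of the set of its general linear transforms. So the closure of all these points has a component $\BB$ dominating $\mathcal S$, and they are dense in $\BB$. Apply Lemma \ref{auxiliary} to $\BB$, and choose a bad example lying in the open set of part (2).

Let $P_n$ be the nonzero homogeneous part of lowest degree of $G\mapsto P(y,F+Q_1G)$, so that $n\leq2\kappa\beta$. The polynomials satisfying conditions (1) and (2) of Lemma \ref{spanning} form a $k$-vector space spanning $K[u]_{\leq j}$. Since $k$ is infinite, one of them satisfies
\[
z:=P_n(G)\neq0.
\]
The element $z\in K$ is the coefficient of $\nu^n$ in $P(y,F+\nu Q_1G)$. As $F$ is defined over $k$, it is a polynomial over $k$ of degree at most $\kappa\beta d$ in $y$ and of degree $n$ in the coefficients of $Q_1G$. So $z$ is regular along $\pi(E)$, and
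\[
\hgt(z)\leq\kappa\beta d\cdot O(h)+2\kappa\beta\cdot O(dh)=O(\kappa\beta dh).
\]

Now evaluate the identity of Lemma \ref{auxiliary}(3) at $(y,F+\nu Q_1G,x)$. Let $w$ be a point of multiplicity $E_w>0$ in $E$. The values of $A_1$ and $A_2$ lie in $\OO_{C,w}[\nu]$. By (\ref{flow}), the values of $f_1$ and $f_2$ are $f_1(x)$ and $f_2(x)+\nu\gamma(x)G(x)$. All their coefficients have order at least $E_w-\ord_w\sigma(x)$. Comparing coefficients of $\nu^n$, we find
\[
\kappa\beta\ord_w\gamma(x)+\ord_w z\geq\kappa\big(E_w-\ord_w\sigma(x)\big).
\]
The functions $\gamma(x)$ and $\sigma(x)$ on $C$ are nonzero and have degree $O(\delta+eh)=O(dh)$. Summing over $w$, applying Lemma \ref{fibers} and dividing by $\kappa$, we obtain
\[
\deg E=O(\beta dh)=O(d^{3/2}h).
\]
The implied constant depends only on $N$ and $D_0$. Taking $c$ larger than this constant gives a contradiction.
\end{proof}

\end{document}
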